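# Gram determinants of Kähler metrics with cone and cusp singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an ample line bundle on a compact complex manifold of dimension $n$, with a metric whose curvature is a Kähler form with cone singularities along a smooth divisor. We expand the logarithm of the Gram determinant of the sections of its $p$-th power up to and including order $p^{n-1}$. The singularities produce a term $p^{n-1}\log p$ and a constant given by the Barnes double zeta function. On Riemann surfaces we also allow cusps, and all coefficients are explicit. This proves, in every genus, Klevtsov's formula for the integer quantum Hall state on a conical surface, and identifies the two constants it left undetermined. We also obtain a Fisher–Hartwig formula for Berezin–Toeplitz determinants in every dimension.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Gram determinants of radial models. 4. Rounding and localization. 5. Proofs of the main results. A. Proof of Lemma 3.2.

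## 1. Introduction

This paper concerns the Gram determinant of the holomorphic sections of a high power of a line bundle with singular curvature. We show that the contribution of the singularities is local and is governed by a one-dimensional model, which we evaluate.

We first fix the setting. Let $X$ be a compact complex manifold of dimension $n$, $L$ an ample line bundle and $E$ any holomorphic line bundle. Metrics on $L$ and $E$ are written locally as $e^{-\varphi}$ and $e^{-\psi}$, and we call $H=(\varphi,\psi)$ a *pair*. With $dd^c=\frac{i}{2\pi}\partial\bar\partial$, set
$$\omega=dd^c\varphi,\qquad dV=\frac{\omega^n}{n!},\qquad \sigma=\log\det(\varphi_{j\bar k}),\qquad \chi=\psi-\frac\sigma2 .$$
For a fixed basis $(S_j)$ of $H^0(X,L^p\otimes E)$, put
$$Z_p(H)=\det\Big(\int_X S_j\overline{S_k}\,e^{-p\varphi-\psi}dV\Big).$$
Up to normalization, $\log Z_p$ is Donaldson's functional [Do]. For $n=1$ it is the generating functional of the integer quantum Hall state [KMMW].

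Fix a smooth pair $H_0$ with $\omega_0>0$. If $H$ is also smooth and $\omega>0$, the Bergman kernel expansion gives
$$\log\frac{Z_p(H)}{Z_p(H_0)}=p^{n+1}\mathcal A_0+p^n\mathcal A_1+p^{n-1}\mathcal A_2+O(p^{n-2}),\tag{1.1}$$
where
$$\begin{aligned}\mathcal A_0&=-\frac1{(n+1)!}\sum_{j=0}^n\int(\varphi-\varphi_0)\,\omega^j\omega_0^{n-j},\\ \mathcal A_1&=-\frac1{n!}\Big(\int(\chi-\chi_0)\,\omega^n+\sum_{j=0}^{n-1}\int(\varphi-\varphi_0)\,dd^c\chi_0\,\omega^j\omega_0^{n-1-j}\Big).\end{aligned}\tag{1.2}$$
The functional $\mathcal A_2$, recalled in Section 2.2, is of Liouville type. It diverges for cone metrics.

Let $D=\bigsqcup D_i$ be a smooth divisor. To each component we attach numbers $\beta,\nu>0$ and a defining section $s$ with a smooth Hermitian norm, and we put $x=|s|^{2\beta}$. We assume the following.

**(A)** On $X\smallsetminus D$ the pair $H$ is smooth and $\omega>0$. Near $D_i$,
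$$\varphi=\varphi_1+\frac x\beta+u,\qquad \psi=\psi_1+(\beta-\nu)\log|s|^2+v,$$
with $\varphi_1,\psi_1$ smooth, $u=O(x^{1+\varepsilon})$ and $v=O(x^\varepsilon)$ for some $\varepsilon>0$. In coordinates $(z,w)$ with $D_i=\{z=0\}$, these two bounds persist after applying any product of the fields $z\partial_z$, $|z|^\beta\partial_{w_k}$ and their conjugates.

**(B)** If $n=1$, then $dd^c\varphi_1=0$. If $n\ge2$, then $\beta\le1$ and $dd^c\varphi_1|_{D_i}>0$; when $\beta=1$ we also require $(dd^c\varphi_1)^n=0$ along $D_i$.

Thus $\omega$ has cone angle $2\pi\beta$, and $\beta-\nu$ is a flux along $D_i$. No rotational symmetry is assumed. Examples include the Kähler–Einstein edge metrics, by the expansion of [JMR], and conical metrics on surfaces with constant curvature near the cone points.

Let $\zeta_2(\varsigma;\beta,\nu)=\sum_{j,m\ge0}(\nu+j+m\beta)^{-\varsigma}$ be the Barnes double zeta function, and define
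$$q=\frac{1+\beta}2-\nu,\qquad h=\frac{q^2}{2\beta}-\frac{(1-\beta)^2}{24\beta},$$
$$c=\zeta_2'(0;\beta,\nu)-\zeta'(-1)+\frac{\log\beta}{12}+\frac{1-\beta}8+\frac q2 .$$
Write $h_i,c_i$ for the values attached to $D_i$, and $V_i=L^{n-1}\cdot D_i/(n-1)!$.

**Theorem 1.1.** *If $H$ satisfies* (A) *and* (B), *there is $\delta>0$ such that, as $p\to\infty$,*
$$\log\frac{Z_p(H)}{Z_p(H_0)}=p^{n+1}\mathcal A_0+p^n\mathcal A_1+p^{n-1}\Big(\mathcal A_2^{\rm ren}+\sum_iV_i(h_i\log p+c_i)\Big)+O(p^{n-1-\delta}).$$
*Here $\mathcal A_0,\mathcal A_1$ are given by* (1.2), *and $\mathcal A_2^{\rm ren}$ is the renormalized value* (5.2) *of $\mathcal A_2$.*

For $n=1$ the renormalization is explicit, and we can also allow *cusps*. At a cusp, with $\varrho=-\log|z|^2$ in some local coordinate,
$$\varphi=-\kappa\log\varrho,\qquad\psi=\nu\varrho-m\log\varrho\qquad(\kappa,\nu>0,\ m\in\mathbb R).\tag{1.3}$$
At a cone point we take $s$ to be a local coordinate $z$. If an integral over the complement of the discs $\{|z|^2<e^{-T}\}$ equals $aT+b\log T+I+o(1)$ as $T\to\infty$, we call $I$ its finite part (f.p.). For a weight $\theta$ and a smooth weight $\theta_0$ on the same bundle, put
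$$\mathcal E(\theta,\theta_0)=\int f\,dd^c\theta_0-\frac12\,{\rm f.p.}\!\int df\wedge d^cf,\qquad f=\theta-\theta_0,$$
$$\mathcal S_p(H,H_0)=-\mathcal E(p\varphi+\chi,\;p\varphi_0+\chi_0)+\frac1{12}\mathcal E(\sigma,\sigma_0).$$
The latter is a quadratic polynomial in $p$. Set $d(p)=h\log p+c$ at a cone point. At a cusp, with $M=\kappa p+m-1$, set
$$d(p)=\Big(\frac12-\nu\Big)\Big(M\log M-M+\frac12\Big)+M\log\frac{\Gamma(\nu)}{\sqrt{2\pi}}+\frac{\log(\kappa p)}{12}-\zeta'(-1)+\frac18 .$$

**Theorem 1.2.** *Let $n=1$. Suppose that $H$ is smooth with $\omega>0$ outside finitely many points, each of which is a cusp or satisfies* (A) *and* (B). *Then, for some $\delta>0$,*
$$\log\frac{Z_p(H)}{Z_p(H_0)}=\mathcal S_p(H,H_0)+\sum_id_i(p)+O(p^{-\delta}).$$
*If there are only cusps, one can take $\delta=1$.*

The case $\kappa=\nu=1$, $m=0$, $E=\mathcal O(-D)$ is that of square integrable sections on a punctured surface, whose Bergman kernel was studied in [AMM] and [SS]. Each puncture then contributes $-\frac12p\log p$ to leading order.

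For smooth metrics on surfaces, the expansion of $Z_p$ and its relation to analytic torsion are treated in [KMMW], [SY] and [Bo]. For singular surfaces, the terms down to $\log p$ at cone points were derived in the physics literature [LCCW]; see [CW] for cusps.

Klevtsov [Kl] proposed that on any conical surface
$$\log\frac{Z_p(H)}{Z_p(H_0)}=c_2p^2+c_1p+\big(\zeta_\Delta(0)-\zeta_{\Delta_0}(0)\big)\log(p\,l)-\frac12\log\frac{\det'\Delta}{\det'\Delta_0}+c_0+O(p^{-1}).$$
He checked this for the spindle and the flat cone. He left open the definition of the length $l$ and the origin of $c_0$, and suggested that $c_0$ might be one twelfth of a regularized Liouville functional. Theorem 1.2 and Kalvin's anomaly formula [Ka] answer both questions.

**Corollary 1.3.** *Let $n=1$, $E$ trivial and $\psi=\psi_0=0$. Let $\omega$ have cone angles $2\pi\beta_i$ and constant curvature near each cone point. Let $\Delta,\Delta_0$ be the Friedrichs Laplacians of $2e^\sigma|dz|^2$ and $2e^{\sigma_0}|dz|^2$. Then*
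$$\begin{aligned}\log\frac{Z_p(H)}{Z_p(H_0)}={}&p^2\mathcal A_0+p\mathcal A_1+\sum_ih_i\log\Big(p\sqrt{2/\beta_i}\Big)-\frac12\log\frac{\det'\Delta}{\det'\Delta_0}\\&-\frac1{12}\mathcal E(\sigma,\sigma_0)+\frac13\sum_i(1-\beta_i+\log\beta_i)+O(p^{-1}),\end{aligned}$$
*where $h_i=(1-\beta_i)^2/(12\beta_i)$ and $\sum h_i=\zeta_\Delta(0)-\zeta_{\Delta_0}(0)$.*

Here $-\mathcal E(\sigma,\sigma_0)$ is a regularized Liouville functional. For the spindle it equals $2(1-\beta+\log\beta)$, and we recover the values $l=\sqrt{2/\beta}$ and $c_0=\frac56(1-\beta+\log\beta)$ of [Kl].

The case $\beta=1$ of Theorem 1.1 concerns Berezin–Toeplitz operators $T_p(\cdot)$ for the smooth pair $H_0$. Normalize $|s_i|$ by $(\omega_0-dd^c|s_i|^2)^n=0$ along $D_i$, and take finite parts by removing the tubes $\{|s_i|^2<e^{-T}\}$. Let $G$ be the Barnes function.

**Corollary 1.4.** *Let $f$ be real and smooth on $X\smallsetminus D$, with $f-\gamma_i\log|s_i|^2$ smooth near $D_i$ and $\gamma_i>-1$. Then*
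$$\begin{aligned}\log\det T_p(e^f)={}&p^n\!\int f\,dV_0+p^{n-1}\,{\rm f.p.}\!\int\Big(f\,dd^c\chi_0+\frac12df\wedge d^cf\Big)\frac{\omega_0^{n-1}}{(n-1)!}\\&+p^{n-1}\sum_iV_i\Big(\frac{\gamma_i^2}2\log p+\frac{\gamma_i}2\log\frac{2\pi}e-\log G(1+\gamma_i)\Big)+O(p^{n-1-\delta}).\end{aligned}$$

For smooth $f$ this is a strong Szegő theorem, see Berman [Be]. In the plane, root singularities were treated by Webb and Wong [WW] and by Bourgade, Dubach, Hartung and Keles [BDHK]. We know of no earlier formula of this kind for $n\ge2$.

The plan is the following. Section 2 recalls the smooth theory. Section 3 evaluates rotation invariant models on a disc. In Section 4 we round off the cone slightly above the magnetic length and compare determinants on both sides of that scale. Section 5 proves the results above. The Appendix contains the computations with Gamma functions.

## 2. Preliminaries

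### 2.1. The local Bergman kernel expansion

We use the expansion in local form; see [BBS] and [MM, Chapters 4 and 6], and [Del] for the decay.

**Theorem 2.1.** *Let $U\subset\mathbb C^n$ be a polydisc centered at $0$. Let $(\varphi,\psi)$ range over a bounded subset of $C^\infty(\overline U)^2$, with $\omega$ uniformly positive. For $\lambda\gg1$ and $a\in\frac14U$, let $f$ maximize $|f(a)|$ among holomorphic functions of norm one in $L^2(U,e^{-\lambda\varphi-\psi}dV)$. Then, uniformly,*
$$(|f|^2e^{-\lambda\varphi-\psi})(a)=\lambda^n+b_1(a)\lambda^{n-1}+b_2(a)\lambda^{n-2}+O(\lambda^{n-3}),$$
*and $|f|^2e^{-\lambda\varphi}=O(\lambda^{-\infty})$ on $\frac34U\smallsetminus\frac12U$.*

The $b_j$ are universal curvature expressions. They are multiplied by $t^{-j}$ when $\varphi$ is multiplied by $t$, and are unchanged by taking a product with a flat factor. By [Lu] and [Wa],
$$b_1\,dV=dd^c\chi\wedge\frac{\omega^{n-1}}{(n-1)!},\qquad b_2\,\omega=dd^c\Big(\frac{\frac12dd^c\psi-\frac13dd^c\sigma}{\omega}\Big)\ \text{ if }n=1.\tag{2.1}$$

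### 2.2. The functionals

Let $B_p$ be the Bergman function of $H^0(X,L^p\otimes E)$. Along a path of smooth pairs,
$$(\log Z_p)^{\textstyle\cdot}=-\int(p\dot\varphi+\dot\psi-\dot\sigma)B_p\,dV.\tag{2.2}$$
This gives (1.1), where $\mathcal A_j(H)$ vanishes at $H_0$ and
$$\dot{\mathcal A}_j=-\int\big(\dot\varphi\,b_j+(\dot\psi-\dot\sigma)b_{j-1}\big)dV,\qquad b_0=1,\quad b_{-1}=0.\tag{2.3}$$
For $j=0,1$ this integrates to (1.2).

Let $n=1$. Since $dd^c\dot\varphi=\dot\sigma\omega$, formula (2.1) gives
$$\dot{\mathcal A}_2=-\int\dot\chi\,dd^c\chi+\frac1{12}\int\dot\sigma\,dd^c\sigma .$$
Also $\dot{\mathcal E}=\int\dot\theta\,dd^c\theta$. Hence, for smooth pairs,
$$p^2\mathcal A_0+p\mathcal A_1+\mathcal A_2=\mathcal S_p(H,H_0).\tag{2.4}$$
If $\widetilde H$ is smooth and $H$ is as in Theorem 1.2, an integration by parts gives
$$\mathcal S_p(H,H_0)=\mathcal S_p(H,\widetilde H)+\mathcal S_p(\widetilde H,H_0).\tag{2.5}$$

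## 3. Gram determinants of radial models

In this section $p$ is real and $H$ is a radial pair on a disc or on $\mathbb C$, smooth with $\omega>0$ outside $0$. We assume that $e^{-p\varphi-\psi}\omega$ is integrable near $0$ for all $p\ge0$. We write $y=\log|z|^2$ and denote $d/dy$ by a prime.

The *model cone* is
$$H_{\beta,\nu}=\big(|z|^{2\beta}/\beta,\ (\beta-\nu)\log|z|^2\big).$$
Pairs on $\mathbb C$ are assumed to equal a model cone near infinity. A *flat germ* is a pair $(a|z|^2+a',a'')$ with constants $a>0$, $a'$, $a''$.

The monomials are orthogonal, with squared norms $n_j=\int|z|^{2j}e^{-p\varphi-\psi}\omega$. Fix $y_1<y_2<y_3$ and let $J=p\varphi'(y_2)+O(1)$. Strict convexity of $\varphi$ in $y$ gives $c_*>0$ such that, for large $p$,
$$\begin{aligned}\int_{y\le y_1}|z|^{2j}e^{-p\varphi-\psi}\omega&\le e^{-c_*(p+j-J)}n_j&&(j\ge J),\\ \int_{y\ge y_3}|z|^{2j}e^{-p\varphi-\psi}\omega&\le e^{-c_*p}\,n_j&&(j<J).\end{aligned}\tag{3.1}$$

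We sum the $\log n_j$ by Laplace's method and the Euler–Maclaurin formula, as is done for radial Coulomb gases in [BKS]. Put $W=p\varphi+\chi$, and call $y$ *admissible* if $J=W'(y)$ is an integer. For such $y$ define
$$A_p(H,y)=\sum_{j<J}\log n_j-I(y)-R(y),$$
where
$$I(y)={\rm f.p.}\!\int_{-\infty}^y\Big(\frac{W'^2}2-\frac{\sigma'^2}{24}\Big),$$
$$R(y)=\frac{yW'^2}2-WW'+\frac{W'}2\log\frac{2\pi}p-\frac{\sigma+y}{12}+\frac{\sigma'}8-\frac{\chi'}2 .$$

**Lemma 3.1.** *For admissible $y,\tilde y$ in a fixed compact interval, $A_p(H,y)-A_p(H,\tilde y)=O(p^{-1})$.*

*Proof.* — Let $\tau=\log\varphi''=\sigma+y$. Then $n_j=\int e^{(j+1/2)y-W}e^{\tau/2}dy$. Let $W^*$ be the Legendre transform of $W$, which is convex on our interval for large $p$. Laplace's method gives
$$\log n_j=W^*(j+\tfrac12)+\frac12\log\frac{2\pi}p+\frac1{p\varphi''}\Big(\frac{\tau''}8-\frac{\tau'^2}{24}-\frac{\chi''}2\Big)+O(p^{-2}),$$
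with the third term evaluated where $W'=j+\frac12$.

Sum over $W'(\tilde y)\le j<W'(y)$ by the midpoint rule. Up to $O(p^{-1})$, the first term yields
$$\int(yW'-W)W''-\frac{[y]}{24}=\Big[\frac{yW'^2}2-WW'-\frac y{24}\Big]+\int\frac{W'^2}2 ,$$
and the third yields
$$\int\Big(\frac{\tau''}8-\frac{\tau'^2}{24}-\frac{\chi''}2\Big)=\Big[\frac{\sigma'}8-\frac{\chi'}2-\frac\sigma{12}-\frac y{24}\Big]-\int\frac{\sigma'^2}{24}.$$
Together with the second term, these add up to the increment of $I+R$. ∎

By Lemma 3.1 and (3.1), $A_p(H,y)$ depends, up to $O(p^{-1})$, only on the germ of $H$ at $0$. Its value is computed in the Appendix.

**Lemma 3.2.** *If the germ of $H$ is a model cone, a cusp or flat, then*
$$A_p(H,y)=d(p)-\tfrac1{12}\log p+\zeta'(-1)+O(p^{-1}),$$
*where $d(p)=0$ in the flat case.*

**Proposition 3.3.** *Let $H,\widetilde H$ be radial pairs that agree for $y\ge y_1$. Suppose that the germ of $H$ is a model cone or a cusp, and that of $\widetilde H$ is flat. With $J$ as in* (3.1),
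$$\sum_{j<J}\log\frac{n_j}{\tilde n_j}=\mathcal S_p(H,\widetilde H)+d(p)+O(p^{-1}).$$
*The same holds for the sum over all $j\ge0$.*

*Proof.* — Take the admissible point near $y_2$ with $W'(y)=J$. The terms $R(y)$ of the two pairs agree. For radial weights, integration by parts gives
$$\mathcal E(\theta,\tilde\theta)=-\frac12\,{\rm f.p.}\!\int(\theta'^2-\tilde\theta'^2)\,dy.\tag{3.2}$$
So the terms $I(y)$ differ by $\mathcal S_p(H,\widetilde H)$, and Lemma 3.2 gives the first claim. By (3.1), the indices $j\ge J$ contribute an exponentially small amount. ∎

## 4. Rounding and localization

In Sections 4.1 and 4.2 the pair $H$ satisfies (A) and (B). We decrease $\varepsilon$ so that $\varepsilon\le\min(\frac12,\frac1{2\beta})$, and $\varepsilon\le\frac1\beta-1$ when $\beta<1$.

### 4.1. Rounding the cone

For each component choose a smooth radial pair $(\Phi,\Psi)$ on $\mathbb C$ with $dd^c\Phi>0$, flat near $0$ and equal to $H_{\beta,\nu}$ for $|z|\ge1$. Let $\vartheta_0$ be smooth, zero on $[0,\frac12]$ and one on $[1,\infty)$. For small $t>0$ define $H^t$ near $D_i$ by
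$$\begin{aligned}\varphi^t&=\varphi_1+t\,\Phi(t^{-1/2\beta}|s|)+\vartheta_0(x/t)\,u,\\ \psi^t&=\psi_1+\Psi(t^{-1/2\beta}|s|)+(1-\nu/\beta)\log t+\vartheta_0(x/t)\,v.\end{aligned}$$
This pair is smooth and equals $H$ where $x\ge t$. We extend it by $H$ to all of $X$.

By (B), each $a\in D$ is the center of holomorphic coordinates $(z,w)$ and frames in which
$$|s|^2=|z|^2(1+O(|z|+|w|)),\qquad \psi_1=O(|z|+|w|),$$
$$\varphi_1=|w|^2+b|z|^2+O((|z|+|w|)^3).$$
Here $b=0$ if $\beta=1$, and $\varphi_1=0$ if $n=1$. To obtain them, make the complex Hessian of $\varphi_1$ block diagonal by a linear change of $w$, and absorb the pluriharmonic terms in the frame. Locally on $D$ these choices can be made smoothly in $a$.

Rescale by $z=t^{1/2\beta}z'$, $w=t^{1/2}w'$. By (A), on compact sets of $(z',w')$ we have, in $C^\infty$ and uniformly in $a$,
$$t^{-1}\varphi^t=\Phi(z')+|w'|^2+O(t^\varepsilon),\qquad\psi^t=\Psi(z')+(1-\nu/\beta)\log t+O(t^\varepsilon).\tag{4.1}$$
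Likewise $\partial_t\varphi^t$ and $t\partial_t\psi^t$ differ by $O(t^\varepsilon)$ in $C^\infty$ from the same quantities for $H_{\beta,\nu}$, which are fixed functions of $z'$. In particular $\omega^t>0$ for $t\le t_0$, if $t_0$ is small.

The discs $\{w=0\}$ locally foliate a neighborhood of $D$. Using a partition of unity, we may therefore integrate over $\{x\le t\}$ first along these discs, where $|z'|\le2$, and then over $D_i$. The measure on $D_i$ is $(dd^c\varphi_1)^{n-1}/(n-1)!$, of mass $V_i$, and the relative error in the volume element is $O(t^\varepsilon)$.

We need a uniform version of the peak section construction of [Ti]. Choose a weight $\Theta$ on $E\otimes K_X^{-1}$ that differs from $\sum_i\max(1-\nu_i,0)\log|s_i|^2$ by a smooth term. If $n=1$, take it harmonic in punctured neighborhoods of $D$. Near $D_i$,
$$\psi^t-\sigma^t=(1-\nu)\log(|s|^2+t^{1/\beta})+O(1).$$
Thus $\Theta\le\psi^t-\sigma^t+C$ and $\Theta\le\psi-\sigma+C$. Moreover $e^{-\Theta}$ is integrable, and $dd^c\Theta\ge-C\omega^t$ on $X\smallsetminus D$. All constants are independent of $t$.

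**Lemma 4.1.** *There is $N$ with the following property for large $p$ and $p^{-1}\le t\le t_0$. Let $U$ be a centered polydisc in one of the above charts, with radii at least one in $(z',w')$. Let $\vartheta$ be a standard cut-off, equal to one on $\frac12U$ and supported in $\frac34U$. Suppose that $f$ is holomorphic on $U$ and $|f|^2e^{-p\varphi^t}\le\eta$ on $\frac34U\smallsetminus\frac12U$. Then some $S\in H^0(X,L^p\otimes E)$ satisfies*
$$\int_X|S-\vartheta f|^2e^{-p\varphi^t-\Theta}\le p^N\eta,\qquad \sup_{\frac14U}|S-f|^2e^{-p\varphi^t}\le p^N\eta .$$

*Proof.* — The manifold $X\smallsetminus D$ admits a complete Kähler metric, and $p\omega^t+dd^c\Theta\ge\omega^t$ on it. By the $L^2$ estimate of [Dem], the equation $\bar\partial g=f\bar\partial\vartheta$ has a solution with
$$\int|g|^2e^{-p\varphi^t-\Theta}\le C\int|f|^2|\bar\partial\vartheta|^2_{\omega^t}e^{-p\varphi^t-\Theta}\le p^N\eta .$$
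The section $S=\vartheta f-g$ is locally square integrable, so it extends across $D$. The Lipschitz constant of $p\varphi^t$ is bounded by a power of $p$. The mean value inequality on balls of polynomially small radius then gives the pointwise bound, after increasing $N$. ∎

### 4.2. The two ranges of scales

Fix $0<\delta\le\varepsilon/7$, and put $\lambda=p^\delta$ and $t=\lambda/p$. Then $\lambda^5t^\varepsilon\le\lambda^{-1}$.

**Proposition 4.2.** *We have*
$$\log\frac{Z_p(H^t)}{Z_p(H_0)}=\sum_{j=0}^2p^{n+1-j}\mathcal A_j(H^t)+O(p^{n-1}\lambda^{-1}).$$

*Proof.* — Let $t\le r\le t_0$. By (4.1), Theorem 2.1 applies to $H^r$ in the coordinates rescaled at $r$, with parameter $pr\ge p^\delta$. The global Bergman function is at most the local one, by restriction. Lemma 4.1, applied to the local extremal function, gives the reverse inequality up to $O(p^{-\infty})$. Hence, on $\{x\le r\}$,
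$$B_p=p^n+b_1p^{n-1}+b_2p^{n-2}+O\big(p^n(pr)^{-3}\big),\qquad b_j=O(r^{-j}).$$

Let the dot denote $r\partial_r$. Then $\dot\varphi=O(r)$ and $\dot\psi-\dot\sigma=O(1)$. Both are supported in $\{x\le r\}$, which has volume $O(r)$. By (2.2) and (2.3),
$$r\partial_r\Big(\log Z_p(H^r)-\sum_{j=0}^2p^{n+1-j}\mathcal A_j(H^r)\Big)=O\big(rp^n(pr)^{-2}\big)=O\Big(\frac{p^{n-1}}{pr}\Big).$$
Integrate against $dr/r$, and use (1.1) for $H^{t_0}$. ∎

On $\mathbb C$ consider the measures
$$m_0=e^{-\lambda\Phi-\Psi}dd^c\Phi,\qquad m_1=|z|^{2(\nu-\beta)}e^{-\lambda|z|^{2\beta}/\beta}dd^c(|z|^{2\beta}/\beta).$$
Let $\Lambda_i(\lambda)=\sum_{j\ge0}\log\big(n_j(m_1)/n_j(m_0)\big)$, where $n_j(m)=\int|z|^{2j}m$.

**Proposition 4.3.** *We have*
$$\log\frac{Z_p(H)}{Z_p(H^t)}=p^{n-1}\sum_iV_i\Lambda_i(\lambda)+O(p^{n-1}\lambda^{-1}).$$

*Proof.* — Let $\mu_0=e^{-p\varphi^t-\psi^t}dV^t$ and $\mu_1=e^{-p\varphi-\psi}dV$. For $0\le\tau\le1$ put
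$$g=\log\frac{\mu_1}{\mu_0},\quad\mu_\tau=e^{\tau g}\mu_0,\qquad g_*=\log\frac{m_1}{m_0},\quad m_\tau=e^{\tau g_*}m_0 .$$
Let $K_\tau$ be the diagonal reproducing kernel of $H^0(X,L^p\otimes E)$ for $\mu_\tau$, and let $k_\tau=\sum_j|z|^{2j}/n_j(m_\tau)$. Differentiation in $\tau$ gives
$$\log\frac{Z_p(H)}{Z_p(H^t)}=\int_0^1\!\!\int_XgK_\tau\mu_\tau\,d\tau,\qquad\Lambda_i=\int_0^1\!\!\int_{\mathbb C}g_*k_\tau m_\tau\,d\tau.\tag{4.2}$$

*The model.* On $|z|\le4$, the density of $m_\tau$ is $|z|^{2\tau(\nu-1)}e^{O(\lambda)}$. Thus $n_j\ge9^je^{-C\lambda}$ and $n_0\le e^{C\lambda}$. For large $C_1$, the indices $j>C_1\lambda$ therefore contribute to $k_\tau$ on $|z|\le2$ only a relative error $O(e^{-\lambda})$.

Each remaining term of $k_\tau m_\tau$ is a probability measure. We have $|g_*|\le C(\lambda+|\log|z||)$, and for large $C_2$ the region $\log|z|\le-C_2\lambda$ contributes $O(e^{-\lambda})$ to the integral below. Consequently
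$$\int_{|z|\le2}(1+|g_*|)\,k_\tau m_\tau=O(\lambda^2).\tag{4.3}$$

*Comparison of the measures.* Let $U=\{|z'|^{2\beta}<\lambda,\ |w'_k|^2<\lambda\}$. On $U$ we have $x+|w|^2=O(\lambda t)$. By (A) and the choice of coordinates, $p\varphi$ and $p\varphi^t$ differ from their product models by $O(p(\lambda t)^{1+\varepsilon})$. The weights $\psi,\psi^t$ and the logarithms of the volume forms differ from theirs by $O((\lambda t)^\varepsilon)$. With $\eta=\lambda^3t^\varepsilon$ we obtain, on $U$,
$$\mu_\tau=t^{n-1+\nu/\beta}\,m_\tau(z')\wedge e^{-\lambda|w'|^2}\frac{(dd^c|w'|^2)^{n-1}}{(n-1)!}\,(1+O(\eta)),\qquad g=g_*(z')+O(\eta).\tag{4.4}$$

*Comparison of the kernels.* We claim that at a point $(z'_0,0)$ with $|z'_0|\le2$,
$$t^{n-1+\nu/\beta}K_\tau=\lambda^{n-1}k_\tau(z_0')\,(1+O(\eta)).\tag{4.5}$$
For the upper bound, restrict sections to $U$ and use (4.4). Monomials are orthogonal for the product measure. For $j\le C_1\lambda$, the norm of $z'^j$ over $U$ differs from its norm over $\mathbb C^n$ by a relative error $O(e^{-c_*\lambda^2})$. The larger indices are negligible as before.

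For the lower bound take
$$f=\sum_{j\le C_1\lambda}\frac{(z'\overline{z'_0})^j}{n_j(m_\tau)} .$$
Then $|f|\le e^{C\lambda}(1+|z'|)^{C_1\lambda}$, so $|f|^2e^{-p\varphi^t}\le e^{-c_*\lambda^2}$ on $U\smallsetminus\frac12U$. Also $\mu_\tau\le e^{C\lambda}e^{-p\varphi^t-\Theta}$. Lemma 4.1 gives a global section whose value at $(z_0',0)$ and whose $\mu_\tau$-norm agree with those of $\vartheta f$, up to relative errors $O(p^{-\infty})$. This proves (4.5).

Finally, $\lambda^{n-1}(dd^c|w'|^2)^{n-1}=p^{n-1}(dd^c|w|^2)^{n-1}$. Integrating along the discs $\{w=0\}$ and using (4.2)–(4.5), we get the claim with error $O(p^{n-1}\lambda^2\eta)=O(p^{n-1}\lambda^{-1})$. ∎

### 4.3. Radial modifications on a surface

For radial data, localization holds up to an exponentially small error, whatever the singularity.

**Proposition 4.4.** *Let $H,\widetilde H$ be as in Theorem 1.2. Suppose that both are radial on a coordinate disc and agree outside its subdisc $\{y<y_1\}$. With $J$ as in* (3.1), *there is $c_*>0$ such that*
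$$\log\frac{Z_p(H)}{Z_p(\widetilde H)}=\sum_{j<J}\log\frac{n_j}{\tilde n_j}+O(e^{-c_*p}).$$

*Proof.* — Let $\mathcal V$ be the space of sections vanishing to order at least $J$ at the center. By orthogonality of the monomials and the first inequality in (3.1), the two norms on $\mathcal V$ have ratio $1+O(e^{-c_*p})$.

The quotient by $\mathcal V$ embeds in the space of polynomials $f=\sum_{j<J}f_jz^j$. By orthogonality, its quotient norm for $H$ is at least $|f|_*=(\sum|f_j|^2n_j)^{1/2}$.

Conversely, let $\vartheta$ be a cut-off on the disc, equal to one for $y\le y_3$. By (3.1), $\|f\bar\partial\vartheta\|\le Ce^{-c_*p}|f|_*$. Solve $\bar\partial g=f\bar\partial\vartheta$ as in Lemma 4.1, with the weight $p\varphi+\Theta$. Near a cusp take $\Theta=\psi-\sigma-\nu\varrho$; it is bounded above and $dd^c\Theta=O(\omega)$.

The minimal solution is linear in $f$ and satisfies $\|g\|\le Ce^{-c_*p}|f|_*$. It is holomorphic on $\{y<y_3\}$, so by (3.1) its Taylor polynomial of degree $<J$ has $|\cdot|_*$-norm at most $2\|g\|$. The map sending $f$ to the Taylor polynomial of $\vartheta f-g$ is thus within $O(e^{-c_*p})$ of the identity.

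Hence every polynomial of degree $<J$ occurs, and the quotient norm is $(1+O(e^{-c_*p}))|\cdot|_*$. The same argument applies to $\widetilde H$. A Gram determinant is the product of those of a subspace and of the quotient, and all dimensions are $O(p)$. The claim follows after decreasing $c_*$. ∎

## 5. Proofs of the main results

*Proof of Theorem 1.1.* — By (2.3) and (4.1), there are constants $a_j$ such that
$$t\partial_t\mathcal A_j(H^t)=t^{2-j}(a_j+O(t^\varepsilon)).$$
The integrands in (1.2) for $H^t$ and $H$ agree outside $\{x\le t\}$, and the integrals over that set tend to zero. So, for some constant $\mathcal A_2^*$,
$$\begin{aligned}\mathcal A_0(H^t)&=\mathcal A_0+\tfrac12a_0t^2+O(t^{2+\varepsilon}),\\ \mathcal A_1(H^t)&=\mathcal A_1+a_1t+O(t^{1+\varepsilon}),\\ \mathcal A_2(H^t)&=\mathcal A_2^*+a_2\log t+O(t^\varepsilon).\end{aligned}\tag{5.1}$$

Write $\mathcal S_\lambda\big(H_{\beta_i,\nu_i},(\Phi,\Psi)\big)=e_i''\lambda^2+e_i'\lambda+e_i$. Proposition 3.3 gives
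$$\Lambda_i(\lambda)=e_i''\lambda^2+e_i'\lambda+e_i+h_i\log\lambda+c_i+O(\lambda^{-1}).$$
Combining this with (5.1) and Propositions 4.2 and 4.3, we find
$$\begin{aligned}&p^{1-n}\Big(\log\frac{Z_p(H)}{Z_p(H_0)}-p^{n+1}\mathcal A_0-p^n\mathcal A_1\Big)=\mathcal A_2^*-a_2\log p+\sum V_i(e_i+c_i)\\&\quad+\Big(\frac{a_0}2+\sum V_ie_i''\Big)\lambda^2+\Big(a_1+\sum V_ie_i'\Big)\lambda+\Big(a_2+\sum V_ih_i\Big)\log\lambda+O(\lambda^{-1}).\end{aligned}$$
This holds with $\lambda=p^\delta$ for every $0<\delta\le\varepsilon/7$, while the left side does not depend on $\delta$. Comparing two values of $\delta$ shows that the three brackets in the last line vanish. Therefore
$$\mathcal A_2^{\rm ren}:=\lim_{t\to0}\Big(\mathcal A_2(H^t)+\sum_iV_i(h_i\log t+e_i)\Big)\tag{5.2}$$
exists, and the theorem holds with $\delta=\varepsilon/7$. The expansion also shows that (5.2) is independent of the rounding. ∎

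*Proof of Theorem 1.2.* — Suppose first that there are no cusps. By (2.4) and (2.5),
$$\mathcal S_p(H,H_0)=\mathcal S_p(H,H^t)+\sum_{j=0}^2p^{2-j}\mathcal A_j(H^t).$$
The coefficients of $p^2$ and $p$ in $\mathcal S_p(H,H^t)$ tend to zero with $t$.

We compute the constant coefficient in the variable $z'$. With the cut-off $|z'|^2=e^{-T}$, each cone point contributes $e_i+O(t^\varepsilon)$. Near $0$,
$$\chi-\chi^t=q\log|z'|^2+O(1),\qquad\sigma-\sigma^t=(\beta-1)\log|z'|^2+O(1),$$
so the divergent term is $\big(\frac{q^2}2-\frac{(\beta-1)^2}{24}\big)T=\beta hT$. Passing to the cut-off $|z|^2=e^{-T}$ replaces $T$ by $T+\beta^{-1}\log t$, which adds $h\log t$. Thus $\mathcal S_p(H,H_0)=p^2\mathcal A_0+p\mathcal A_1+\mathcal A_2^{\rm ren}$, and Theorem 1.1 gives the result.

In general, replace $H$ near each cusp by a smooth radial pair with flat germ. This is possible because $\varphi$ is increasing and strictly convex in $y$. By Propositions 4.4 and 3.3, each replacement $H\rightsquigarrow\widetilde H$ satisfies
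$$\log\frac{Z_p(H)}{Z_p(\widetilde H)}=\mathcal S_p(H,\widetilde H)+d(p)+O(p^{-1}),$$
where $\mathcal S_p$ is computed on the disc. These local terms add as in (2.5). We conclude by the case already treated, or by (1.1) and (2.4) if there are no cone points. ∎

*Proof of Corollary 1.3.* — Here $\nu=\beta$ and $\chi=-\sigma/2$, so $\mathcal A_2^{\rm ren}=-\frac16\mathcal E$, with $\mathcal E=\mathcal E(\sigma,\sigma_0)$. Put $\xi_i=\zeta_2'(0;\beta_i,1)-\zeta'(-1)$. Since $\zeta_2'(0;\beta,\beta)=\zeta_2'(0;\beta,1)+\frac12\log\beta$, the constant term in Theorem 1.2 is
$$-\frac{\mathcal E}6+\sum_i\Big(\xi_i+\frac7{12}\log\beta_i+\frac38(1-\beta_i)\Big).\tag{5.3}$$

Write $f=\sigma-\sigma_0=(\beta_i-1)\log|z|^2+f_i+o(1)$ near the $i$-th point. Stokes' formula gives
$$2\mathcal E=\int_{X\smallsetminus D}f\,(dd^c\sigma+dd^c\sigma_0)+\sum_i(\beta_i-1)f_i .$$
The two metrics have equal area. In our notation, [Ka, Theorem 1.1] therefore reads
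$$\log\frac{\det'\Delta}{\det'\Delta_0}=\frac{\mathcal E}6-\sum_i\Big(2\xi_i+h_i\log\frac{\beta_i}2+\frac{1-\beta_i}{12}+\frac12\log\beta_i\Big),$$
and [Ka, Section 1.2] gives $\zeta_\Delta(0)-\zeta_{\Delta_0}(0)=\sum h_i$. Eliminating $\sum\xi_i$ from (5.3) yields the formula with error $O(p^{-\delta})$.

It remains to improve the error. Near a cone point there is a coordinate in which $\varphi=(\beta k)^{-1}\log(1+k|z|^{2\beta})$, where $k=0$ stands for the model cone; see [Ka, Section 2.2]. By Proposition 4.4, the proof of Proposition 3.3 and (1.1), the error equals, up to $O(p^{-1})$, the sum over the cone points of
$$r_p(y)=A_p(H,y)-d(p)+\tfrac1{12}\log p-\zeta'(-1).$$
Each $r_p(y)$ tends to zero at admissible points, by Theorem 1.2 applied after smoothing the other cone points.

For $k=0$, Lemma 3.2 gives $r_p=O(p^{-1})$. Otherwise put $a=1+j/\beta$ and $P=p/(\beta|k|)$. Up to exponentially small relative errors, $n_j$ is the Beta integral $|k|^{-a}B(a,P+2-a)$ if $k>0$, and $|k|^{-a}B(a,P-1)$ if $k<0$. By (A.1), (A.2) and Stirling's formula,
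$$r_p(y)=\sum_{0\le i\le2,\ 0\le l\le1}r_{il}(y)\,p^i(\log p)^l+O(p^{-1})$$
uniformly on a compact interval, with continuous coefficients. Admissible points are $O(p^{-1})$-dense. Starting from the dominant term, we conclude that every $r_{il}$ vanishes. ∎

*Proof of Corollary 1.4.* — We have $\det T_p(e^f)=Z_p(H)/Z_p(H_0)$ for $H=(\varphi_0,\psi_0-f)$. This pair satisfies (A) and (B) with $\beta=1$, $\nu=1+\gamma$ and $\varphi_1=\varphi_0-|s|^2$. Then $h=\gamma^2/2$, and the value of $c$ follows from the classical identity
$$\zeta_2'(0;1,1+\gamma)=\zeta'(-1)+\frac\gamma2\log2\pi-\log G(1+\gamma).$$
Take $\Phi=|z|^2$, so that $H^t=(\varphi_0,\psi_0-f^t)$. By (2.1) and (2.3),
$$\mathcal A_2(H^t)=\int\Big(f^t\,dd^c\chi_0+\frac12df^t\wedge d^cf^t\Big)\frac{\omega_0^{n-1}}{(n-1)!}.$$
The tube $\{|s_i|^2\le t\}$ contributes $\frac12V_i\int_{-\infty}^0\Psi'^2dy+o(1)$, which is $-V_ie_i+o(1)$ by (3.2). Hence (5.2) is the finite part in the statement. ∎

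## Appendix A. Proof of Lemma 3.2

Write $F(a)=\zeta_2'(0;\beta,a)$. The difference $\zeta_2(\varsigma;\beta,a)-\zeta_2(\varsigma;\beta,a+1)$ is $\beta^{-\varsigma}$ times a Hurwitz zeta function. Lerch's formula gives
$$F(a)-F(a+1)=\log\Gamma\Big(\frac a\beta\Big)-\frac12\log2\pi+\Big(\frac a\beta-\frac12\Big)\log\beta.\tag{A.1}$$
With $Y=a-\frac{1+\beta}2$ we have
$$\Gamma(\varsigma)\zeta_2(\varsigma;\beta,a)=\int_0^\infty\frac{r^{\varsigma-1}e^{-Yr}\,dr}{4\sinh(r/2)\sinh(\beta r/2)} .$$
Expanding the denominator at $r=0$ gives, as $Y\to\infty$,
$$F(a)=-\Big(\frac{Y^2}{2\beta}-\frac{1+\beta^2}{24\beta}\Big)\log Y+\frac{3Y^2}{4\beta}+O(Y^{-2}).\tag{A.2}$$
By Lemma 3.1 and (3.1), we may compute on the full model in each case.

**1. The cone.** Here $\sigma=\log\beta+(\beta-1)y$ and $\chi=qy-\frac12\log\beta$. With $Y=pe^{\beta y}$ we have $J=Y+q$, so $\nu+J-\frac{1+\beta}2=Y$. The norms are
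$$n_j=\Gamma\Big(\frac{j+\nu}\beta\Big)\Big(\frac\beta p\Big)^{(j+\nu)/\beta}.$$
By (A.1),
$$\sum_{j<J}\log n_j=F(\nu)-F(\nu+J)+\frac J2\log\frac{2\pi\beta}p-\frac{Y^2-q^2}{2\beta}\log p .$$
On the other hand, $I=\frac{Y^2}{4\beta}+\frac{qY}\beta+\big(\frac{q^2}2-\frac{(\beta-1)^2}{24}\big)y$, and therefore
$$I+R=\Big(\frac{Y^2}{2\beta}-\frac{1+\beta^2}{24\beta}\Big)\log\frac Yp-\frac{3Y^2}{4\beta}+\frac J2\log\frac{2\pi\beta}p-\frac{\log\beta}{12}+\frac{\beta-1}8-\frac q2 .$$
Subtracting and using (A.2), we obtain the required value
$$A_p=\Big(h-\frac1{12}\Big)\log p+F(\nu)+\frac{\log\beta}{12}+\frac{1-\beta}8+\frac q2+O(p^{-1}).$$

**2. The flat germ.** For a flat germ, $A_p$ is unchanged by adding constants to $\varphi,\psi$ and by dilating $z$. This reduces the claim to the cone with $\beta=\nu=1$, where $F(1)=\zeta'(-1)$.

**3. The cusp.** Put $q=\frac12-\nu$, $\varrho=-y$ and $Y=M/\varrho$. Then
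$$\sigma=\log\kappa-2\log\varrho+\varrho,\qquad W=-q\varrho-M\log\varrho-\tfrac12\log\kappa,\qquad J=Y+q .$$
The norms are $n_j=\kappa\,\Gamma(M)(j+\nu)^{-M}$; for $\kappa=\nu=1$ and $m=0$ this is [AMM, Lemma 3.1]. Hence
$$\sum_{j<J}\log n_j=J\log(\kappa\Gamma(M))-M\log\Gamma(Y+\tfrac12)+M\log\Gamma(\nu).$$
Set
$$Q=MY\log\varrho+\frac J2\log\frac{2\pi\kappa}p+\frac\varrho{24}+\Big(\frac1{12}-\frac{m-1}2\Big)\frac1\varrho .$$
Stirling's formula gives
$$\sum_{j<J}\log n_j=Q+q(M\log M-M)+M\log\frac{\Gamma(\nu)}{\sqrt{2\pi}}+O(p^{-1}).$$
Direct integration gives
$$I=\frac{MY}2-qM\log\varrho-\frac{q^2\varrho}2-\frac1{6\varrho}-\frac{\log\varrho}6+\frac\varrho{24},$$
whence $I+R=Q-\frac{\log\kappa}{12}-\frac18-\frac q2$. The difference is $d(p)-\frac1{12}\log p+\zeta'(-1)+O(p^{-1})$. ∎
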